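# The weak Flandrin conjecture: a proof in the plane and counterexamples in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integral of the Wigner distribution of a normalized function over any convex subset of the plane is bounded by an absolute constant. This answers a question of Delourme, Duyckaerts and Lerner. We also show that the corresponding conjecture in $\mathbb R^{2d}$ fails, by a power of the diameter, for every $d\ge4$.

## 1. The problem and the results

For Schwartz functions $u,v$ on $\mathbb R^d$, the Wigner distribution and the Weyl quantization are defined by
$$W(u,v)(x,\xi)=\int u(x+\tfrac t2)\overline{v(x-\tfrac t2)}e^{-2\pi it\cdot\xi}\,dt,\qquad \langle \mathrm{Op}(f)u,v\rangle=\int fW(u,v).$$
In 1988 Flandrin [5] conjectured that
$$\int_KW(u,u)\le C\|u\|_2^2\quad\text{for every convex set }K, \tag{F}$$
with $C=1$. He proved this for discs, and Lieb and Ostrover [10] proved it for balls in $\mathbb R^{2d}$. Delourme, Duyckaerts and Lerner [3] showed that $C=1$ fails for large squares; see also [13].

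They asked whether (F) holds in the plane with *some* constant. This is the **weak Flandrin conjecture**. It is posed again in Lerner's memoir [9], and it is stated for all $d$ by Bennett, Gutiérrez, Nakamura and Oliveira [2].

To my knowledge, the best previous general results are the following, both for $d=1$.

* Lerner [9] proved (F) for convex $N$-gons with $C=O(\sqrt N)$.
* Bennett, Gutiérrez, Nakamura and Oliveira [2, §10] proved (F) for all convex sets with an $\varepsilon$-loss in the measure of $K$.

We remove both losses and obtain $L^p$ bounds as well.

**Theorem A.** *For $1<p<\infty$ there is a constant $C_p$ such that, for every convex $K\subset\mathbb R^2$ and all $u,v\in\mathcal S(\mathbb R)$,*
$$\Big|\int_KW(u,v)\Big|\le C_p\|u\|_p\|v\|_{p'}.$$
*In particular, the weak Flandrin conjecture is true in the plane.*

Integrating over level sets gives $\|\mathrm{Op}(f)\|_{L^p\to L^p}\le C_p\|f\|_\infty$ for every $f\ge0$ on $\mathbb R^2$ with convex superlevel sets. No smoothness is required.

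**Theorem B.** *Let $d\ge4$.*

1. *Let $0<\gamma<d-3$. There is $c>0$ such that, for all large $r$, there are a convex polytope $K\subset B(0,r)\subset\mathbb R^{2d}$ and $u\in\mathcal S(\mathbb R^d)$ with $\|u\|_2=1$ and $\int_KW(u,u)\ge cr^\gamma$.*
2. *There is a convex set $K\subset\mathbb R^{2d}$ for which $\sup\{\int_KW(u,u):u\in\mathcal S,\ \|u\|_2=1\}=+\infty$.*

Thus, for $d\geq 4$, even the version of (F) with an $\varepsilon$-loss in the measure of $K$ is false. The cases $d=2,3$ are not decided here.

## 2. The method

The problem can be stated in the language of quantum harmonic analysis, due to Werner [12] and developed for general abelian phase spaces by Fulsche and Galke [7]. A function is convolved with an operator by
$$f*A=\int f(z)U_zAU_z^*\,dz,$$
where the $U_z$ are the phase-space translations. That theory rests on the orthogonality relation
$$\int|\langle u,U_z\psi\rangle|^2dz=\|u\|_2^2\|\psi\|_2^2, \tag{1}$$
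which gives $\|f*A\|\le\|f\|_\infty\|A\|_{\mathcal T^1}$ for trace-class $A$.

Let $Ru(x)=u(-x)$ be the parity operator. For $z=(m,\xi)$, its translate $R_z=U_zRU_z^*$ is
$$R_zu(x)=e^{4\pi i(x-m)\cdot\xi}u(2m-x).$$
The Grossmann–Royer formula says
$$W(u,v)(z)=2^d\langle R_zu,v\rangle,\qquad \mathrm{Op}(1_K)=2^d\,1_K*R. \tag{2}$$
Since $R$ is not trace class, (1) does not apply directly. Our proofs use affine symplectic maps adapted to $\partial K$, and involve sums that resemble (1).

In the plane, convexity gives a substitute for (1) with an affordable loss (Lemma 3). For $d\ge4$, we construct a convex set whose boundary carries a family of symplectic maps that violates the discrete analogue of (1). Lemma 4 converts this into a counterexample.

## 3. Proof of Theorem A

In this section, implicit constants depend at most on the Lebesgue exponents. We write
$$m=\frac{x+y}2,\qquad t=x-y.$$

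### 3.1. Reduction to a singular integral

**Proposition 1.** *Let $\varphi\in C^\infty(\mathbb R)$ be real with $\varphi''>0$. For $u,v\in C_c^\infty(\mathbb R)$, put*
$$B_\varphi(u,v)=\lim_{\delta\to0}\iint_{|t|>\delta}\frac{e^{it\varphi(m)}}{t}u(y)\overline{v(x)}\,dx\,dy.$$
*Then $|B_\varphi(u,v)|\lesssim\|u\|_p\|v\|_{p'}$, uniformly in $\varphi$.*

We first deduce Theorem A. By density we may take $u,v\in C_c^\infty$. Since $W(u,v)\in L^1$, uniform bounds pass to almost-everywhere limits of indicator functions. The Fourier transform of the Heaviside function gives
$$\int_{\{\xi>\varphi(x)\}}W(u,v)=\tfrac12\langle u,v\rangle-\tfrac1{2\pi i}B_{2\pi\varphi}(u,v).$$
So the theorem holds for epigraphs of functions as in Proposition 1.

A convex set has null boundary, and its interior, if nonempty, is an increasing union of convex polygons. It therefore suffices to treat a polygon
$$K=\{x\in I,\ \varphi_-(x)\le\xi\le\varphi_+(x)\}.$$
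We have
$$1_K=1_{\{x\in I,\ \xi\ge\varphi_-(x)\}}+1_{\{x\in I,\ \xi\le\varphi_+(x)\}}-1_{I\times\mathbb R}.$$
The integral of $W(u,v)$ over $I\times\mathbb R$ is $\int_Iu\bar v$.

For the first term, extend $\varphi_-$ to a convex Lipschitz function on $\mathbb R$. Add $n\operatorname{dist}(\cdot,I)$, mollify at scale $n^{-2}$, and add $x^2/n$. The indicators of the resulting epigraphs converge almost everywhere to the first term.

The second term reduces to the first because $W(u,v)(x,-\xi)=\overline{W(\bar u,\bar v)(x,\xi)}$. It remains to prove Proposition 1.

### 3.2. The decomposition

We use a critical radius in the spirit of Fefferman and Phong [4], and a splitting into near and far parts as in Ricci–Stein [11].

Let $d\mu=\varphi''dx$, and define $\rho(x)>0$ by
$$\rho(x)^2\,\mu([x-\rho(x),x+\rho(x)])=1.$$
If $|x-x'|<\rho(x)$, the interval of radius $\rho(x)-|x-x'|$ about $x'$ lies in the interval of radius $\rho(x)$ about $x$. Hence $\rho(x')\ge\rho(x)-|x-x'|$, so $\rho$ is 1-Lipschitz.

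The map $x\mapsto x+\rho(x)/4$ is thus an increasing bijection of $\mathbb R$ without fixed points. Let $(m_a)_{a\in\mathbb Z}$ be one of its orbits, and put $r_a=\rho(m_a)$. Then $m_a\to\pm\infty$ as $a\to\pm\infty$, and
$$m_{a+1}-m_a=\frac{r_a}4,\qquad \frac34\le \frac{r_{a+1}}{r_a}\le\frac54,\qquad \mu([m_a-r_a,m_a+r_a])=r_a^{-2}. \tag{3}$$

Choose a smooth partition of unity $\chi_a\ge0$ with $|\chi_a^{(l)}|\lesssim r_a^{-l}$ for $l\le2$ and
$$\operatorname{supp}\chi_a\subset[m_{a-1},m_{a+1}]\subset J_a:=[m_a-r_a/3,\ m_a+r_a/3].$$
On $J_a$ we have $\frac23r_a\le\rho\le\frac43r_a$.

Fix a smooth even function $0\le\beta\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\eta(s)=(\beta(s)-\beta(2s))1_{s>0}$, which is supported in $[\frac12,2]$. For $k\ge3$, let $T_{k,a}$ be the operator with kernel
$$\chi_a(m)\,\eta\Big(\frac t{2^kr_a}\Big)\frac{e^{it\varphi(m)}}t,$$
and let $T_k=\sum_aT_{k,a}$. Then
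$$B_\varphi(u,v)=B_0(u,v)+\sum_{k\ge3}\langle(T_k-T_k^*)u,v\rangle. \tag{4}$$
Here $B_0$ is defined like $B_\varphi$, with the additional factor
$$\vartheta(x,y)=\sum_a\chi_a(m)\beta\Big(\frac t{4r_a}\Big).$$
For given $u,v\in C_c^\infty$, only finitely many pairs $(k,a)$ contribute.

### 3.3. The near part

Let $M$ be the Hardy–Littlewood maximal operator and $H^*$ the maximal truncated Hilbert transform. Both are bounded on $L^p$ for $1<p<\infty$. Let $\Phi$ be a real primitive of $\varphi$.

First suppose $|t|\le\rho(x)/2$. If $\chi_a(m)\ne0$, then $r_a\ge\frac34\rho(m)\ge\frac9{16}\rho(x)\ge|t|$. Thus $\vartheta=1$. Comparing $\varphi$ with its tangent at $m$ gives
$$|t\varphi(m)-\Phi(x)+\Phi(y)|\le t^2\mu([x-\rho(x),x+\rho(x)])=t^2/\rho(x)^2.$$
Replacing the phase by $\Phi(x)-\Phi(y)$ therefore changes the kernel by at most $1/\rho(x)$. So this region contributes at most a constant times
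$$\int\big(H^*(e^{-i\Phi}u)+Mu\big)|v|.$$

Now suppose $|t|>\rho(x)/2$, so that $\rho(m)<3|t|$. On the support of the $a$-th term of $\vartheta$ we have $\frac29r_a\le|t|\le8r_a$, and $x,y\in J_a^*:=[m_a-5r_a,m_a+5r_a]$. This region contributes at most a constant times
$$\sum_a\frac1{r_a}\int_{J_a^*}|u|\int_{J_a^*}|v|\lesssim\sum_a\int_{m_a}^{m_{a+1}}Mu\,Mv=\int Mu\,Mv.$$
Hence
$$|B_0(u,v)|\lesssim\|u\|_p\|v\|_{p'}. \tag{5}$$

### 3.4. Factoring the far pieces

Fix $k\ge3$, and put $\lambda=2^k$ and $h_a=r_a/\lambda$. Let $\ell_a$ be the tangent line to $\varphi$ at $m_a$, and let $\Phi_a$ be a real primitive of $\ell_a$. Multiplication by $e^{i\Phi_a}$ implements the affine symplectic map that takes the $x$-axis to this tangent line.

Fix $\theta\in C_c^\infty((\frac16,3))$ with $0\le\theta\le1$ and $\theta=1$ on $[\frac15,2]$. Define
$$\theta_a^\pm(x)=\theta\Big(\pm\frac{x-m_a}{\lambda r_a}\Big),\qquad G_a=(1+h_a\partial)^{-1},\qquad S_a^\pm=e^{i\Phi_a}\theta_a^\pm G_a.$$
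On $L^2$, the Fourier multiplier $G_a$ satisfies $\|G_a\|\le1$ and $\|\partial G_a\|\le h_a^{-1}$.

**Lemma 2.** *We have $T_{k,a}=S_a^+X_a(S_a^-)^*$, where $\|X_a\|_{L^2\to L^2}\lesssim\lambda^{-1}$.*

*Proof.* Put $\varphi_a=\varphi-\ell_a$. Since $\Phi_a(x)-\Phi_a(y)=t\ell_a(m)$, the operator $Y_a=e^{-i\Phi_a}T_{k,a}e^{i\Phi_a}$ has the smooth, compactly supported kernel $Ae^{i\Psi}$, where
$$A=\chi_a(m)\,\eta\Big(\frac t{\lambda r_a}\Big)\frac1t,\qquad\Psi=t\varphi_a(m).$$
Because $\lambda\ge8$, both $x-m_a$ and $m_a-y$ lie in $[\lambda r_a/5,2\lambda r_a]$ on its support. Hence $Y_a=\theta_a^+Y_a\theta_a^-$.

By (3), $|\varphi_a'|\le r_a^{-2}$ and $|\varphi_a|\le r_a^{-1}$ on $J_a$. On the support of $A$, for $i,j\in\{0,1\}$, we therefore have
$$|\partial_x^i\partial_y^jA|\lesssim\frac{r_a^{-i-j}}{\lambda r_a},\qquad|\Psi_x|+|\Psi_y|\lesssim h_a^{-1},\qquad\Psi_{xy}=\tfrac14t\varphi''(m).$$

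Let $X_a$ have kernel $(1+h_a\partial_x)(1+h_a\partial_y)(Ae^{i\Psi})$. Integration by parts gives $Y_a=G_aX_aG_a^*$, which proves the factorization. The kernel of $X_a$ is bounded by a constant times
$$F(m)=\frac{1_{J_a}(m)}{\lambda r_a}\big(1+r_a^3\varphi''(m)\big),$$
and $\|F\|_1\lesssim\lambda^{-1}$ by (3). Finally, Cauchy–Schwarz in $t$ gives
$$\iint F(m)\,|u(m-\tfrac t2)v(m+\tfrac t2)|\,dt\,dm\le2\|F\|_1\|u\|_2\|v\|_2.\qquad\square$$

### 3.5. Orthogonality along a convex curve

**Lemma 3.** *For either sign and every $u\in L^2$,*
$$\sum_a\|(S_a^\pm)^*u\|_2^2\lesssim k\lambda^{3/4}\|u\|_2^2.$$

*Proof.* Let $\mathcal A_j=\{a:2^j\le r_a<2^{j+1}\}$. By (3), the points $m_a$ with $a\in\mathcal A_j$ are $2^{j-2}$-separated. This separation and the last identity in (3) are the only properties of the grid that we use. Both are invariant under reflection, so it suffices to treat $S_a=S_a^+$.

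For $a<b$, put $\gamma_{ab}=\|S_b^*S_a\|$. Let $f_a,f_b$ be unit vectors, and set $g_a=\theta_a^+G_af_a$ and $g_b=\theta_b^+G_bf_b$. The function $g_a$ is supported in $I_a=m_a+\lambda r_a[\frac16,3]$ and satisfies
$$\|g_a\|_2\le1,\quad\|g_a'\|_2\lesssim\lambda/r_a,\quad\|g_a\|_\infty\lesssim(\lambda/r_a)^{1/2},\quad\|g_a\|_1\lesssim(\lambda r_a)^{1/2}.$$
The same holds with $b$ in place of $a$.

If $\gamma_{ab}\ne0$, there is $x\in I_a\cap I_b$. Then $\lambda r_b/6\le x-m_b<x-m_a\le3\lambda r_a$, so
$$r_b\le18r_a,\qquad m_b-m_a\le3\lambda r_a. \tag{6}$$
The size estimates give
$$\gamma_{ab}\lesssim\min\{1,\lambda(r_b/r_a)^{1/2}\}. \tag{7}$$

Convexity gives a second bound, because forward tangent rays separate. For $x\in I_b$,
$$L(x):=\ell_b(x)-\ell_a(x)=\int_{m_a}^{m_b}(x-s)\,d\mu(s)\ \ge\ D_{ab}:=\int_{m_a}^{m_b}(m_b-s)\,d\mu(s).$$
Also $0\le L'/L\le(x-m_b)^{-1}\le6/(\lambda r_b)$ there. Integrating by parts and using (6),
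$$\Big|\int g_a\overline{g_b}\,e^{i(\Phi_a-\Phi_b)}\Big|\le\int_{I_b}\Big|\Big(\frac{g_a\overline{g_b}}L\Big)'\Big|\lesssim\frac\lambda{r_bD_{ab}}.$$
Thus
$$\gamma_{ab}\lesssim\frac{\lambda}{r_bD_{ab}}. \tag{8}$$

*The sum over $a$.* Fix $b$. By (6) and separation, each class $\mathcal A_j$ contains $O(\lambda)$ indices $a<b$ with $\gamma_{ab}\ne0$, and only classes with $2^j\gtrsim r_b$ occur. By (7),
$$\sum_{a<b}\gamma_{ab}\lesssim\lambda\sum_{i\ge0}\min\{1,\lambda2^{-i/2}\}\lesssim k\lambda. \tag{9}$$

*The sum over $b$.* Fix $a$ and $j$. List the elements of $\mathcal A_j$ greater than $a$ as $b_1<b_2<\cdots$. For $n\ge40$, consider the intervals
$$[m_{b_i}-r_{b_i},\ m_{b_i}+r_{b_i}],\qquad9\le i\le n/2.$$
There are at least $n/4$ of them, and each has $\mu$-measure at least $2^{-2j-2}$. By separation, no point lies in more than 17 of them, and all are contained in $[m_a,\ m_{b_n}-n2^{j-4}]$. Hence $D_{ab_n}\gtrsim n^22^{-j}$.

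Put $w_j=\min\{1,\lambda(2^j/r_a)^{1/2}\}$. By (7) and (8),
$$\gamma_{ab_n}\lesssim\min\{w_j,\lambda n^{-2}\}.$$
For $n<40$ this follows from (7) alone. The sum over $n$ is $O((\lambda w_j)^{1/2})$. By (6), only classes with $2^j\le18r_a$ occur, so
$$\sum_{b>a}\gamma_{ab}\lesssim\lambda^{1/2}\sum_{i\ge0}\min\{1,\lambda2^{-i/2}\}^{1/2}\lesssim k\lambda^{1/2}. \tag{10}$$

By Schur's test, the triangular matrix $(\gamma_{ab})_{a<b}$ has $\ell^2$ operator norm at most the geometric mean of the bounds (9) and (10). This is $O(k\lambda^{3/4})$. Since $\|S_a\|\le1$, every finite family $(f_a)$ in $L^2$ satisfies
$$\Big\|\sum_aS_af_a\Big\|_2^2\lesssim k\lambda^{3/4}\sum_a\|f_a\|_2^2.$$
The lemma is the dual inequality. $\square$

### 3.6. Conclusion

Lemmas 2 and 3 and Cauchy–Schwarz give
$$|\langle T_ku,v\rangle|\lesssim\lambda^{-1}\sum_a\|(S_a^-)^*u\|_2\,\|(S_a^+)^*v\|_2\lesssim k2^{-k/4}\|u\|_2\|v\|_2. \tag{11}$$
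Together with (4) and (5), this proves Proposition 1 for $p=2$, and hence the planar conjecture.

For other exponents we use Lacey's theorem [8]. It states in particular that
$$\mathcal M(u,v)(m)=\sup_{s>0}\frac1s\int_{-s}^s|u(m-\tau)v(m+\tau)|\,d\tau$$
is bounded from $L^q\times L^{q'}$ to $L^1$ for $1<q<\infty$.

Taking absolute values in the kernel and using $\sum_a\chi_a=1$ gives $|\langle T_ku,v\rangle|\lesssim\int\mathcal M(u,v)$. So $T_k$ is bounded on every such $L^q$, uniformly in $k$ and $\varphi$. Interpolation with (11) gives $\|T_k\|_{L^p\to L^p}\lesssim2^{-\delta_pk}$ for some $\delta_p>0$, and the same holds for $p'$. Summing in (4) proves Proposition 1 and Theorem A. $\blacksquare$

## 4. Proof of Theorem B

### 4.1. From a failure of orthogonality to a large Wigner integral

Let $\psi(x)=2^{d/4}e^{-\pi|x|^2}$. We use the following standard facts [6, Chapters 1 and 4].

For each linear symplectic map $g$ of $\mathbb R^{2d}$, there is a unitary operator $V_g$, unique up to a phase, with $V_gR_zV_g^*=R_{gz}$. The function $V_g^*\psi$ is a multiple of $e^{-\pi x\cdot Mx}$, where $M$ is a complex symmetric matrix with positive definite real part. Moreover,
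$$W(V_g\psi,V_g\psi)(z)=2^de^{-2\pi|g^{-1}z|^2}>0.$$
Moyal's identity $|\langle u,v\rangle|^2=\int W(u,u)W(v,v)$ then gives
$$\nu(g)^2:=|\langle V_g\psi,\psi\rangle|^2=2^d\det(I+g^Tg)^{-1/2}. \tag{12}$$

**Lemma 4.** *Let $(g_j)$ be a finite family of linear symplectic maps. Let $C_j\subset g_jB(0,\frac18)$ be pairwise disjoint measurable sets, each of measure at least $\kappa>0$. Let $E$ be a measurable set disjoint from all of them. Then there are a set $S$ of indices and a Schwartz function $u$ with $\|u\|_2=1$ such that*
$$\int_{E\,\cup\,\bigcup_{j\in S}C_j}W(u,u)\ge2^{d-2}\kappa N,\qquad N=\Big(\sum_j\nu(g_j)^2\Big)^{1/2}.$$

*Proof.* Choose phases so that $\psi_j=V_{g_j}\psi$ satisfies $\langle\psi_j,\psi\rangle=\nu(g_j)$. For $z=(m,\xi)$ and $w=m+i\xi$, we have
$$R_z\psi(x)=\psi(x)e^{4\pi x\cdot w-4\pi m\cdot w},$$
where the dot product is bilinear. Let $M$ be the matrix of the Gaussian $V_{g_j}^*\psi$. By (2) and Gaussian integration,
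$$W(\psi_j,\psi)(g_jz)=2^d\langle R_z\psi,V_{g_j}^*\psi\rangle=2^d\nu(g_j)\exp\big(4\pi w\cdot(I+\overline M)^{-1}w-4\pi m\cdot w\big).$$
The Hermitian part of $I+\overline M$ is at least $I$, so its inverse has norm at most 1. For $|z|\le\frac18$, the exponent therefore has modulus at most $8\pi|z|^2\le\pi/8$. Since $e^{-\pi/8}\cos(\pi/8)>\frac12$,
$$\operatorname{Re}W(\psi_j,\psi)\ge2^{d-1}\nu(g_j)\quad\text{on }C_j. \tag{13}$$

Take independent uniform signs $\sigma_j$, and put
$$c_j=\nu(g_j)/N,\qquad u_\sigma=\psi+\sum_j\sigma_jc_j\psi_j,\qquad E_\sigma=E\cup\bigcup_{\sigma_j=1}C_j.$$
Then $\mathbb E\|u_\sigma\|_2^2=2$. Pointwise,
$$\mathbb E\,W(u_\sigma,u_\sigma)=W(\psi,\psi)+\sum_jc_j^2W(\psi_j,\psi_j)\ge0,$$
$$\mathbb E\,[\sigma_jW(u_\sigma,u_\sigma)]=2c_j\operatorname{Re}W(\psi_j,\psi).$$
Since $1_{E_\sigma}=1_E+\frac12\sum_j(1+\sigma_j)1_{C_j}$, (13) gives
$$\mathbb E\int_{E_\sigma}W(u_\sigma,u_\sigma)\ge\sum_jc_j\int_{C_j}\operatorname{Re}W(\psi_j,\psi)\ge2^{d-1}\kappa N=2^{d-2}\kappa N\;\mathbb E\|u_\sigma\|_2^2.$$
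Hence some $\sigma$ with $u_\sigma\ne0$ satisfies $\int_{E_\sigma}W(u_\sigma,u_\sigma)\ge2^{d-2}\kappa N\|u_\sigma\|_2^2$. $\square$

### 4.2. Convex sets with many caps

Identify $(x,\xi)\in\mathbb R^{2d}$ with
$$z=(x_1+i\xi_1,\ x_2-i\xi_2,\ \dots,\ x_d-i\xi_d)\in\mathbb C^d,$$
and put $[z,z']=z_1\overline{z_1'}-\sum_{j\ge2}z_j\overline{z_j'}$. The imaginary part of this form is $\xi\cdot x'-x\cdot\xi'$. Its isometry group $U(1,d-1)$ therefore consists of symplectic maps.

Every $g\in U(1,d-1)$ can be written as $k_1b_sk_2$. Here $k_1,k_2\in U(1)\times U(d-1)$, and $b_s$ is the real hyperbolic rotation by $s\ge0$ in the first two coordinates. Thus $|[ge_1,e_1]|=\cosh s$, and the real singular values of $g$ are $e^s,e^s,e^{-s},e^{-s},1,\dots,1$. With (12), this gives
$$\|g\|\le2|[ge_1,e_1]|,\qquad\nu(g)=|[ge_1,e_1]|^{-1}. \tag{14}$$

For each $p\in\mathbb C^d$ with $[p,p]=1$, choose $g_p\in U(1,d-1)$ with $g_pe_1=p$. Then $\nu(g_p)=|p_1|^{-1}$.

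**Lemma 5.** *Let $0<c\le1$. Let $P\subset\{p:[p,p]=1\}$ satisfy*
$$\operatorname{Re}[p,p']\ge\max\{8,\ c|[p,p']|\}\qquad(p\ne p'). \tag{15}$$
*Then there are a convex set $K$ and open half-spaces $H_p$ such that the caps $C_p=K\cap H_p$ are pairwise disjoint and satisfy*
$$C_p\subset g_pB(0,\tfrac18),\qquad |C_p|\ge\kappa(c,d)>0.$$
*If $P$ is finite, $K$ is a polytope contained in the ball of radius $\max_P|p_1|$ about the origin.*

*Proof.* Let $Q$ be a closed cube centred at $e_1$ and contained in $B(e_1,c/4)$. Put $\varepsilon=c/80$ and
$$K=\operatorname{conv}\bigcup_{p\in P}g_p(\varepsilon Q),\qquad L_p(z)=\operatorname{Re}[z,p],\qquad H_p=\{L_p<2\varepsilon\}.$$
Let $p,p'\in P$, possibly equal, and put $h=g_p^{-1}g_{p'}$. Then $[he_1,e_1]=[p',p]$, so (14) and (15) give $\|h\|\le\frac2c\operatorname{Re}[p,p']$.

Write $z\in g_{p'}(\varepsilon Q)$ as $\varepsilon g_{p'}(e_1+w)$ with $|w|\le c/4$. Then
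$$L_p(z)=\varepsilon\operatorname{Re}[h(e_1+w),e_1]\ge\frac\varepsilon2\operatorname{Re}[p,p'],\qquad|g_p^{-1}z|\le\frac54\varepsilon\|h\|\le\frac5cL_p(z).$$
In particular, $L_p\ge0$ on every generating set, and $L_p\ge4\varepsilon$ on all of them except $g_p(\varepsilon Q)$. By convexity, the inequalities
$$|g_p^{-1}z|\le\frac5cL_p(z),\qquad L_p(z)+L_{p'}(z)\ge4\varepsilon\quad(p\ne p')$$
hold throughout $K$. The first gives $C_p\subset g_pB(0,\frac18)$, and the second gives disjointness.

On $g_p(\varepsilon Q)$ we have $L_p\le\frac54\varepsilon$, so $|C_p|\ge|\varepsilon Q|$. The last assertion follows from (14). $\square$

### 4.3. A large set satisfying (15)

We need a set $P$ satisfying (15) for which $\sum_P|p_1|^{-2}$ is large. We use the horizontal lift of a Cantor set to the Heisenberg group, a construction known from sub-Riemannian geometry [1]. From now on, constants may depend on $d$ and on a fixed integer $q\ge16$.

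Let $D=\{0,\dots,q-2\}^{2d-4}\subset\mathbb R^{2d-4}=\mathbb C^{d-2}$. Use the Hermitian product on $\mathbb C^{d-2}$ that is linear in the first variable. For a word $\omega\in D^n$, define
$$\zeta=\sum_iq^{-i}\omega_i,\qquad\tau=\sum_{i<j}q^{-i-j}\operatorname{Im}\langle\omega_j,\omega_i\rangle,\qquad s=q^{n+2}.$$
Define $p=p(\omega)\in\mathbb C^d$ by
$$\Big(\frac{p_1+p_2}{\sqrt2},\ \frac{p_1-p_2}{\sqrt2},\ (p_3,\dots,p_d)\Big)=s\Big(1,\ \frac{|\zeta|^2+s^{-2}}2+i\tau,\ \zeta\Big).$$
For two words, of possibly different lengths, direct calculation gives
$$[p,p']=ss'\Big(\frac{|\zeta-\zeta'|^2+s^{-2}+s'^{-2}}2+i\big(\tau-\tau'-\operatorname{Im}\langle\zeta,\zeta'\rangle\big)\Big). \tag{16}$$
In particular, $[p,p]=1$. Let $P_n=p(D^n)$ and $P_\infty=\bigcup_{n\ge1}P_n$.

**Lemma 6.** *Distinct words give distinct points, and $P_\infty$ satisfies (15) for some $c=c(q,d)>0$.*

*Proof.* Take two distinct words and pad them with zeros, which changes neither $\zeta$ nor $\tau$. If the padded words agree, the imaginary part of (16) vanishes.

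Otherwise, let $i$ be the first position at which they differ. Considering one real coordinate in which $\omega_i$ and $\omega_i'$ differ, we get
$$|\zeta-\zeta'|\ge q^{-i}\Big(1-\frac{q-2}{q-1}\Big)\ge q^{-i-1}. \tag{17}$$
Write $\zeta=\zeta_0+\alpha$ and $\zeta'=\zeta_0+\alpha'$, where $\zeta_0$ comes from the common prefix. Then $|\alpha|,|\alpha'|\lesssim q^{-i}$. Both $\tau-\tau'$ and $\operatorname{Im}\langle\zeta,\zeta'\rangle$ equal
$$\operatorname{Im}\langle\alpha-\alpha',\zeta_0\rangle+O(q^{-2i}).$$
By (17), their difference is $O(|\zeta-\zeta'|^2)$. So in all cases (16) gives $|[p,p']|\lesssim\operatorname{Re}[p,p']$.

If the words have different lengths, then $\operatorname{Re}[p,p']\ge\frac12(s/s'+s'/s)\ge q/2\ge8$. If they have the same length $n$, then $i\le n$, and (17) gives $\operatorname{Re}[p,p']\ge q^2/2\ge8$. In either case $p\ne p'$, since $[p,p]=1$. $\square$

The set $P_n$ has $(q-1)^{(2d-4)n}$ elements, and each satisfies $|p_1|\lesssim q^n$. Therefore
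$$\Big(\sum_{p\in P_n}\nu(g_p)^2\Big)^{1/2}\gtrsim q^{n\gamma_q},\qquad\gamma_q=(d-2)\frac{\log(q-1)}{\log q}-1. \tag{18}$$
As $q\to\infty$, $\gamma_q\to d-3$. Given $0<\gamma<d-3$, fix $q$ with $\gamma_q\ge\gamma$.

### 4.4. Conclusion

Let $P$, $K$ and $H_p$ be as in Lemma 5. For $S\subset P$, put
$$K_S=K\setminus\bigcup_{p\in P\setminus S}H_p=\Big(K\setminus\bigcup_{p\in P}C_p\Big)\cup\bigcup_{p\in S}C_p.$$
This set is convex, because it is the intersection of $K$ with closed half-spaces.

*Part 1.* Take $P=P_n$. By Lemmas 4–6 and (18), there are $S$ and a normalized Schwartz function $u$ with
$$\int_{K_S}W(u,u)\gtrsim q^{n\gamma}.$$
The polytope $K_S$ lies in $B(0,Cq^n)$, with $C$ independent of $n$. Given a large $r$, choose $n$ with $Cq^n\le r<Cq^{n+1}$.

*Part 2.* Take $P=P_\infty$, and identify its subsets with the points of the compact space $\{0,1\}^P$. For fixed $u\in\mathcal S$, the map $S\mapsto\int_{K_S}W(u,u)$ is continuous, since the caps are disjoint and $W(u,u)\in L^1$. So, for each positive integer $l$, the set
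$$\mathcal U_l=\Big\{S:\int_{K_S}W(u,u)>l\text{ for some normalized }u\in\mathcal S\Big\}$$
is open.

It is also dense. Fix $S_0\subset P$ and finitely many coordinates. For all large $n$, the set $P_n$ avoids these coordinates. Apply Lemma 4 to the caps indexed by $P_n$, with $E=K_{S_0\setminus P_n}$. By (18), for large $n$ this gives an element of $\mathcal U_l$ that agrees with $S_0$ outside $P_n$.

By Baire's theorem, some $S$ belongs to every $\mathcal U_l$. The convex set $K_S$ has the required property. $\blacksquare$
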